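\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\CN}{\mathbb C^N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\sF}{\mathscr F}
\newcommand{\cH}{\mathcal H}
\newcommand{\bs}{\setminus}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\subjclass[2020]{32E20}
\title[Cantor sets and curves in $\C^2$]{Cantor sets and curves in $\C^2$ with\\ polynomial hulls free of analytic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cantor sets, arcs, and simple closed curves are constructed in $\C^2$ whose polynomial hulls are nontrivial and contain no analytic discs. The curves disprove a conjecture made by Wermer in 1954. The sets have Hausdorff dimension one and their hulls have Hausdorff dimension two. Neither these dimensions nor that of the ambient space can be lowered.
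\end{abstract}

\maketitle

\section{Introduction}

The polynomial hull $\wh X$ of a compact set $X\subset\CN$ is called \emph{nontrivial} if it differs from $X$. For some time it was expected that analytic discs are present in every nontrivial hull. Stolzenberg \cite{Stol} showed that they need not be, and further examples in $\C^2$ were found by Wermer \cite{W82} and by Duval and Levenberg \cite{DL}, among others. Rectifiable curves behave better: Alexander \cite{Al} proved that a rectifiable simple closed curve $J$ either satisfies $P(J)=C(J)$ or bounds a one-dimensional analytic variety. Wermer \cite{W54} had conjectured in 1954 that this alternative holds for \emph{every} simple closed curve in $\C^2$ (see the account in \cite[Section~1]{I1}).

The work closest to the present paper is that of Izzo and Levenberg \cite{IL}. Over an arbitrary compact set in $\CN$ with nontrivial hull they constructed a compact set in $\C^{N+1}$, with totally disconnected fibers, whose hull is nontrivial and contains no analytic discs. In this way they obtained a Cantor set in $\C^3$ with such a hull. Izzo gave a second construction in $\C^3$ \cite{I1}, showed that the Cantor set can be rationally convex \cite{I2}, and obtained arcs and simple closed curves in $\C^3$ \cite{I3,I4}. The question of whether there are examples in $\C^2$ is left open in \cite{I3}. We answer it by a construction that does not raise the dimension.

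To state the general result, call a holomorphic map $f:\Sigma\to\CN$ of a compact bordered Riemann surface a \emph{patch}, and call $f(\partial\Sigma)$ its \emph{boundary}. For an open set $U\subset\CN$, let $\sS(U)$ be the union of the images of all patches with boundary in $U$. This is an open set containing $U$, so the operation can be iterated. We put
\[
\sS^0(U)=U,\qquad \sS^{k+1}(U)=\sS(\sS^k(U)),\qquad \sS^\infty(U)=\bigcup_{k\ge0}\sS^k(U).
\]

\begin{theorem}\label{main}
Let $U$ be an open set in $\CN$, $N\ge2$, and let $F$ be a nonempty finite subset of $\sS^\infty(U)$. Let $h:(0,\infty)\to(0,\infty)$ be an increasing function with $h(t)/t\to0$ as $t\to0$, and put $h^*(t)=th(t)$. Then $U$ contains a Cantor set $Y$ such that
\begin{enumerate}
\item[(i)] $F\subset\wh Y\bs Y$,
\item[(ii)] $\wh Y$ contains no analytic discs,
\item[(iii)] the Hausdorff measures $\cH^h(Y)$ and $\cH^{h^*}(\wh Y)$ are zero.
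\end{enumerate}
\end{theorem}

Cantor sets in $\C^2$ with nontrivial hull go back to Rudin \cite{Ru}, whose example has a Riemann surface in its hull. In the later examples of Vitushkin \cite{Vit} and J\"oricke \cite{Jo} the hull has interior. Taking for $U$ a neighborhood of the boundary of a disc in Theorem~\ref{main}, we get the following.

\begin{corollary}\label{cantor}
In $\C^2$ there is a Cantor set $Y$ whose polynomial hull is nontrivial and contains no analytic discs. It can be chosen so that $Y$ has Hausdorff dimension $1$ and $\wh Y$ has Hausdorff dimension $2$.
\end{corollary}

\begin{corollary}\label{curve}
Corollary~\ref{cantor} remains true with an arc, or with a simple closed curve, in place of the Cantor set.
\end{corollary}

A variety bounded by the curve $J$ of Corollary~\ref{curve} would lie in $\wh J$, so there is no such variety. Yet $P(J)\ne C(J)$, since $\wh J\neq J$. Thus Wermer's conjecture is false.

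The three dimensions in these corollaries are the smallest possible. In $\C$ a nontrivial hull has interior. In $\CN$, a compact set $X$ with nontrivial hull satisfies
\begin{equation}\label{lower}
\cH^1(X)>0\qquad\text{and}\qquad \cH^2(\wh X)>0
\end{equation}
(see \cite[Section~1.6]{Stout}), which also shows that Theorem~\ref{main} fails for $h(t)=t$. The sets in the corollaries have two-dimensional measure zero and hence are rationally convex.

Theorem~\ref{main} dispenses with the extra dimension in \cite[Theorem~1.1]{IL}, but it does not contain that theorem, which applies to every nontrivial hull. We do not know whether (i) and (ii) can be achieved when $F$ is only assumed to lie in the hull of a compact subset of $U$. Nor do we know whether a Cantor set $Y\subset\C^2$ with nontrivial hull can have the invertible elements dense in $P(Y)$, as can happen in $\C^3$ \cite{I1}.

We obtain $Y$ by shrinking $U$ infinitely often while keeping $F$ in $\sS^\infty(U)$. It is easy to cut $U$ into small pieces, but doing so increases the number of iterations of $\sS$ needed to reach $F$. The difficulty is then to remove the discs from a hull that is built in several stages. The next result allows two stages to be merged, at the cost of adding an arbitrarily thin neighborhood of finitely many patches.

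\begin{theorem}\label{merge}
Let $U\subset\CN$ be open. Let $\sF$ be a family of patches, invariant under translation, such that each point of $\sS(U)$ is the value at an interior point of some member of $\sF$ with boundary in $U$. Then for every compact set $L\subset\sS^2(U)$ there are finitely many members of $\sF$, with boundaries in $U$, such that
\[
L\subset\sS(U\cup V)
\]
for every open set $V$ that contains their images.
\end{theorem}

The set $V$ cannot be omitted. Let $T$ be the unit circle, let $T^+$ and $T^-$ be its closed right and left halves, and let $U$ be a small neighborhood of $(T^+\times\{0\})\cup(T^-\times T)$ in $\C^2$. Then $\sS(U)\supset T\times\{0\}$, so the origin is in $\sS^2(U)$. It is not in $\sS(U)$, by the argument principle, because $z_1$ has a continuous logarithm on $U$.

The proof of Theorem~\ref{merge} adapts the gluing of discs used by Poletsky \cite{Po} and by Bu and Schachermayer \cite{BS}. In their construction a small part of the boundary is left uncontrolled. The point here is that this part can be confined near patches chosen in advance of $V$. The use of square roots to destroy discs in Lemma~\ref{thin} is due to Wermer \cite{W82}, following an idea of Cole. Cutting a set into pieces while preserving its hull is the idea behind the Cantor sets of \cite{Vit,Jo,I1}.

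We end the introduction by fixing terminology. The hull $\wh X$ consists of the points $z$ such that $|p(z)|\le\max_X|p|$ for every polynomial $p$, and $P(X)$ is the closure of the polynomials in $C(X)$. The open unit disc is denoted by $\Delta$, and an \emph{analytic disc} is the image of an injective holomorphic map $\Delta\to\CN$. A \emph{compact bordered Riemann surface} $\Sigma$ is the closure of a relatively compact, smoothly bounded domain in a connected, noncompact Riemann surface. A patch is required to be holomorphic on a neighborhood of $\Sigma$ and is allowed to be constant.

\section{The Proofs}

The following elementary facts will be used throughout. In them $U$ is an open subset of $\CN$.

\begin{enumerate}
\item[(a)] Let $R$ be a connected, noncompact Riemann surface, and let $f:R\to\CN$ be holomorphic with $f^{-1}(\CN\bs U)$ compact. Then each point of $R$ is interior to a compact bordered surface $\Sigma\subset R$ with $f(\partial\Sigma)\subset U$. To see this, exhaust $R$ by smoothly bounded domains.
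\item[(b)] Each point of $\sS(U)$ is the value at an \emph{interior} point of a patch with boundary in $U$, since a thin collar can be added to $\Sigma$.
\item[(c)] If $L\subset\sS^k(U)$ is compact, then $L\subset\sS^k(W)$ for some open set $W\Subset U$. Indeed, $\sS$ commutes with increasing unions of open sets, because the boundary of a patch is compact.
\item[(d)] If $U$ lies in a compact set $X$, then $\sS^\infty(U)\subset\wh X$, by the maximum principle.
\item[(e)] The hull of the intersection of a decreasing sequence of compact sets is the intersection of their hulls.
\end{enumerate}

Green functions are taken to be positive, and they are extended by $0$ to the boundary and by $+\infty$ to the pole. Our first lemma is a standard correction of periods.

\begin{lemma}\label{modulus}
Let $\Sigma$ be a compact bordered Riemann surface, let $G$ be its Green function with pole at $p\in\Int\Sigma$, and let $u$ be continuous on $\Sigma$ and harmonic on $\Int\Sigma$. Then for infinitely many positive integers $n$ there is a holomorphic function $\phi$ on $\Int\Sigma$ that vanishes at $p$ and nowhere else and satisfies
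\[
\bigl|\log|\phi|-n(u-G)\bigr|\le1\quad\text{on }\Int\Sigma\bs\{p\}.
\]
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_s$ be closed curves in $\Int\Sigma\bs\{p\}$ that form a basis of $H_1(\Int\Sigma,\Z)$. A noncompact Riemann surface carries holomorphic $1$-forms with arbitrarily prescribed periods \cite[Theorem~28.6]{Fo}. Applying this to a collar neighborhood of $\Sigma$, we obtain bounded harmonic functions $v_1,\dots,v_s$ on $\Int\Sigma$ such that the conjugate of $v_j$ has period $2\pi\delta_{jl}$ along $\gamma_l$.

Let $2\pi c_j$ be the period of the conjugate of $u-G$ along $\gamma_j$. By Dirichlet's theorem on simultaneous approximation, for infinitely many $n$ there are integers $m_j$ with $\sum_j|m_j-nc_j|\sup|v_j|\le1$. The conjugate of
\[
w=n(u-G)+\sum_j(m_j-nc_j)v_j
\]
has period $2\pi m_j$ along $\gamma_j$ and period $2\pi n$ around $p$. Hence $w=\log|\phi|$ for a holomorphic function $\phi$ whose only zero is one of order $n$ at $p$.
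\end{proof}

\begin{proof}[Proof of Theorem~\ref{merge}]
Since $L$ is compact, it is enough to prove the conclusion with $L$ replaced by some neighborhood $O$ of a given point $x\in\sS^2(U)$.

\smallskip
\emph{Step 1: Choice of the patches and of $O$.}
Choose a patch $f:\Sigma\to\CN$ with boundary in $\sS(U)$ and a point $p\in\Int\Sigma$ with $f(p)=x$. For each $\xi\in\partial\Sigma$, the hypotheses on $\sF$ give a member $g$ of $\sF$ that vanishes at an interior point and is such that $f(\xi)+g$ has boundary in $U$. The last condition persists when $\xi$ is moved slightly. We can therefore divide $\partial\Sigma$ into closed arcs $I_1,\dots,I_m$, meeting only at end points, and choose patches $g_j:\Sigma_j\to\CN$ in $\sF$ and points $p_j\in\Int\Sigma_j$ so that
\[
g_j(p_j)=0\qquad\text{and}\qquad f(I_j)+g_j(\partial\Sigma_j)\subset U.
\]
Fix $r>0$ such that $U$ contains the $3r$-neighborhood of each of the compact sets $f(I_j)+g_j(\partial\Sigma_j)$.

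The required patches are the translates $f(\xi)+g_j$, where $1\le j\le m$ and $\xi$ is an end point of $I_j$. Let $C$ be the union of their images. By the Weierstrass theorem for noncompact Riemann surfaces, there is a function $q$, holomorphic near $\Sigma$, that equals $1$ at $p$ and vanishes at the end points of all the arcs $I_j$. Let $O$ be the open ball with center $x$ and radius $r/\max_\Sigma|q|$.

\smallskip
\emph{Step 2: Construction of a curve.}
Now let $V$ be an open set containing $C$, and let $x+v\in O$. We must show that $x+v\in\sS(U\cup V)$. The map $f_v=f+qv$ sends $p$ to $x+v$, differs from $f$ by less than $r$ on $\Sigma$, and agrees with $f$ at the end points of the arcs. Choose $\rho\in(0,r)$ such that $V$ contains the $2\rho$-neighborhood of $C$. In the interior of $I_j$ choose a closed arc $I_j'$ so large that
\begin{equation}\label{ends}
\dist\bigl(f_v(\xi)+g_j(\eta),\,C\bigr)<\rho\quad\text{for all }\xi\in I_j\bs I_j'\text{ and }\eta\in\Sigma_j.
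\end{equation}
Let $u_j:\Sigma\to[-1,0]$ be a continuous function, harmonic on $\Int\Sigma$, that equals $0$ on $I_j'$ and equals $-1$ at the points of $\partial\Sigma$ not interior to $I_j$. Let $G$ and $G_j$ be the Green functions of $\Sigma$ and $\Sigma_j$ with poles at $p$ and $p_j$.

Apply Lemma~\ref{modulus} on $\Sigma_j$ with $u=0$ to get an integer $n_j$ and a function $\pi_j$, taking $n_j$ so large that
\begin{equation}\label{outer}
\dist\bigl(g_j(\eta),\,g_j(\partial\Sigma_j)\bigr)<r\quad\text{whenever }n_jG_j(\eta)\le5.
\end{equation}
Then apply the lemma on $\Sigma$ with $u=u_j$ to get an integer $k_j$ and a function $\phi_j$, taking $k_j$ so large that
\begin{equation}\label{inner}
\|g_j(\eta)\|<\rho/m\quad\text{whenever }n_jG_j(\eta)\ge k_j.
\end{equation}
Let $A$ be the set of points $(\xi,\eta_1,\dots,\eta_m)$ of $\Int\Sigma\times\prod_j\Int\Sigma_j$ such that
\[
\pi_j(\eta_j)=e^{-3}\phi_j(\xi)\qquad(j=1,\dots,m).
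\]
The only point of $A$ with $\xi=p$ is $a_0=(p,p_1,\dots,p_m)$. At every other point of $A$ the estimates of Lemma~\ref{modulus} give
\begin{equation}\label{band}
1\le n_jG_j(\eta_j)+k_j\bigl(u_j(\xi)-G(\xi)\bigr)\le5\qquad(j=1,\dots,m).
\end{equation}
Since $u_j-G\le0$, it follows that $G_j(\eta_j)\ge1/n_j$ on $A$. So $\eta_j$ stays in a compact subset of $\Int\Sigma_j$, and the projection $A\to\Int\Sigma$ is proper. Its fibers are finite because the $\pi_j$ are nonconstant. As $A$ is defined by $m$ equations in a manifold of dimension $m+1$, it is an analytic set of pure dimension one. No irreducible component of $A$ is compact, since each has a nonconstant holomorphic map to $\Int\Sigma$.

\smallskip
\emph{Step 3: The boundary of the curve.}
Define $\Phi$ on $\Sigma\times\prod_j\Sigma_j$ by
\[
\Phi(\xi,\eta_1,\dots,\eta_m)=f_v(\xi)+\sum_{j=1}^m g_j(\eta_j),
\]
so that $\Phi(a_0)=x+v$. Let $\overline A$ be the closure of $A$ in this compact product, and let $a=(\xi,\eta_1,\dots,\eta_m)$ be a point of $\overline A\bs A$. We claim that $\Phi(a)\in U\cup V$.

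By properness, $\xi\in\partial\Sigma$. Thus $G(\xi)=0$ and $\xi\in I_j$ for some $j$. The inequalities \eqref{band} hold at $a$ by continuity. For $l\ne j$ we have $u_l(\xi)=-1$, so $n_lG_l(\eta_l)\ge k_l$, and \eqref{inner} applies. Hence
\[
\|\Phi(a)-f_v(\xi)-g_j(\eta_j)\|<\rho.
\]
If $\xi\notin I_j'$, then \eqref{ends} shows that $\Phi(a)$ is within $2\rho$ of $C$, and so lies in $V$. If $\xi\in I_j'$, then $u_j(\xi)=0$, so $n_jG_j(\eta_j)\le5$. By \eqref{outer}, $\Phi(a)$ is then within $\rho+2r<3r$ of $f(\xi)+g_j(\partial\Sigma_j)$, and so lies in $U$. This proves the claim.

Consequently, the points of $A$ at which $\Phi\notin U\cup V$ form a compact set. Applying (a) to the normalization of an irreducible component of $A$ through $a_0$, we conclude that $x+v\in\sS(U\cup V)$.
\end{proof}

From now on $N\ge2$. For $K\subset\CN$ and $1\le\nu\le N$ put
\[
\beta_\nu(K)=\sup\bigl\{|\sigma_\nu'(0)| : \sigma=(\sigma_1,\dots,\sigma_N):\Delta\to K\text{ is holomorphic}\bigr\},
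\]
with $\beta_\nu(\emptyset)=0$. If $\beta_\nu(K)=0$ for every $\nu$, then composing with automorphisms of $\Delta$ shows that every holomorphic map $\Delta\to K$ is constant.

For the next three lemmas, fix an index $\nu$, a number $\ep>0$, and a function $h$ as in Theorem~\ref{main}. Call a patch \emph{thin} if its image lies in a closed, purely one-dimensional analytic subvariety $Z$ of $\CN$ with $\beta_\nu(Z)<\ep$. Translates of thin patches are thin.

\begin{lemma}\label{thin}
If $U\subset\CN$ is open, then each point $x\in\sS(U)$ is the value at an interior point of a thin patch with boundary in $U$.
\end{lemma}

\begin{proof}
We may assume that $\nu=1$. Choose a patch $f:\Sigma\to\CN$, a point $p\in\Int\Sigma$ with $f(p)=x$, and $r>0$ such that $U$ contains the $4r$-neighborhood of $f(\partial\Sigma)$. By adding a collar to $\Sigma$ and forming the double, we can regard a neighborhood of $\Sigma$ as an open subset of a compact Riemann surface $M$ with $M\bs\Sigma$ connected. Fix $p_\infty\in M\bs\Sigma$, and put $M'=M\bs\{p_\infty\}$.

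By Runge's theorem for compact Riemann surfaces \cite{Ro}, every function holomorphic near $\Sigma$ is a uniform limit on $\Sigma$ of meromorphic functions on $M$ having no pole other than $p_\infty$. Choose an $N$-tuple $g=(g_1,\dots,g_N)$ of such functions with $\|g-f\|<r$ on $\Sigma$. After a small perturbation, $g_1$ is nonconstant. Then $g_1:M'\to\C$ is proper and has finitely many critical values.

Bloch's theorem provides an absolute constant $b>0$ such that every holomorphic function $\psi$ on $\Delta$ with $\psi'(0)\ne0$ maps some subdomain of $\Delta$ biholomorphically onto a disc of radius $b|\psi'(0)|$. Fix $\delta\in(0,b\ep)$, and let $\Lambda$ be a translate of the lattice $\delta\Z+i\delta\Z$ that contains no critical value of $g_1$. Let $Q$ be an entire function whose zeros are simple and are exactly the points of $\Lambda$. The zeros of $Q\circ g_1$ are simple, so
\[
R=\bigl\{(\xi,s)\in M'\times\C : s^2=Q(g_1(\xi))\bigr\}
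\]
is a Riemann surface, a two-sheeted branched cover of $M'$. Choose $\tau>0$ such that $\tau|s|<r$ on the part of $R$ over $\Sigma$, and define $\tilde g:R\to\CN$ by
\[
\tilde g(\xi,s)=g(\xi)+(0,\tau s,0,\dots,0).
\]
The first component of $\tilde g$ is proper. Hence $\tilde g$ is proper, and $Z=\tilde g(R)$ is a closed, purely one-dimensional subvariety of $\CN$.

Let $\sigma:\Delta\to Z$ be holomorphic. We claim that $\sigma_1'$ vanishes wherever $\sigma_1$ takes a value $\lambda\in\Lambda$. Otherwise a branch $w$ of $\sigma_2\circ\sigma_1^{-1}$ is holomorphic on a small disc about $\lambda$. We may assume that $g_1$ is unbranched over this disc, with inverse branches $\xi_1,\dots,\xi_d$. Since $\sigma$ takes its values in $Z$,
\[
\prod_{l=1}^d\Bigl[\bigl(w(z)-g_2(\xi_l(z))\bigr)^2-\tau^2Q(z)\Bigr]=0
\]
on the disc. One of the factors must vanish identically. Then $Q$ has a holomorphic square root near its simple zero $\lambda$, which is impossible. This proves the claim. Every disc of radius $\delta$ meets $\Lambda$, so Bloch's theorem now gives $b|\sigma_1'(0)|\le\delta$. Thus $\beta_1(Z)\le\delta/b<\ep$.

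Finally, let $\tilde p\in R$ lie over $p$, and put $\tilde f=\tilde g-\tilde g(\tilde p)+x$. Then $\tilde f(\tilde p)=x$, and $\tilde f$ maps into a translate of $Z$. For $\xi\in\Sigma$ we have $\|\tilde f(\xi,s)-f(\xi)\|<4r$, so $\tilde f$ maps the points over $\partial\Sigma$ into $U$. The lemma follows on applying (a) to the component containing $\tilde p$ of the part of $R$ over $\Int\Sigma$.
\end{proof}

For a compact set $K$, let $\cH^h_\infty(K)$ be the infimum of $\sum_j h(\diam B_j)$ over all finite covers of $K$ by open balls $B_j$, and define $\cH^{h^*}_\infty(K)$ in the same way. Call a compact set $E\subset\CN$ \emph{small} if
\[
\beta_\nu(\wh E)<\ep,\qquad \cH^h_\infty(E)<\ep,\qquad \cH^{h^*}_\infty(\wh E)<\ep.
\]
The empty set is small.

\begin{lemma}\label{small}
The union of a small set and the boundaries of finitely many thin patches lies in the interior of a small set.
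\end{lemma}

\begin{proof}
By induction it suffices to treat a small set $E$ and the boundary $\Gamma$ of a single thin patch. Let $Z$ be a variety as in the definition of thinness, and put $K=E\cup\Gamma$.

We first recall why $\wh K\subset\wh E\cup Z$ (compare \cite[Lemma~1.7.4]{Stout}). Given $y\notin\wh E\cup Z$, there are an entire function $\psi$ that vanishes on $Z$ and a polynomial $P$ with $|P|<1$ on $E$ such that $\psi(y)=P(y)=1$. For large $n$, the entire function $\psi P^n$ has modulus less than $1$ on $K$ and equals $1$ at $y$. So $y\notin\wh K$.

If $\sigma:\Delta\to\wh K$ is holomorphic, then $\sigma^{-1}(Z)$ is either all of $\Delta$ or discrete. In the second case $\sigma$ maps a dense subset of $\Delta$, and hence all of $\Delta$, into $\wh E$. Therefore
\[
\beta_\nu(\wh K)\le\max\{\beta_\nu(\wh E),\beta_\nu(Z)\}<\ep.
\]
As $t\to0$, the set $\Gamma$ can be covered by $O(t^{-1})$ balls of diameter $t$. The set $\wh K\cap Z$ is the image of a compact subset of the normalization of $Z$, so it can be covered by $O(t^{-2})$ such balls. Since $h(t)/t\to0$, we get $\cH^h_\infty(\Gamma)=0$ and $\cH^{h^*}_\infty(\wh K\cap Z)=0$. It follows that $K$ is small.

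Let $K_n$ be the closed $(1/n)$-neighborhood of $K$. By (e), the sets $\wh K_n$ decrease to $\wh K$. Montel's theorem then gives $\beta_\nu(\wh K_n)\to\beta_\nu(\wh K)$. Also, an open cover of $K$ covers $K_n$ for large $n$, and likewise for $\wh K$ and $\wh K_n$. So $K_n$ is small when $n$ is large.
\end{proof}

\begin{lemma}\label{shrink}
Let $k\ge1$, let $U\subset\CN$ be open, and let $F\subset\sS^k(U)$ be finite. Then every small set $E$ is contained in a small set $E'$ such that $F\subset\sS^k(U\cap\Int E')$.
\end{lemma}

\begin{proof}
We argue by induction on $k$, for all $U$ and $E$ at once. If $k=1$, Lemma~\ref{thin} gives thin patches through the points of $F$ with boundaries in $U$, and Lemma~\ref{small} supplies $E'$.

Let $k\ge2$. Since $F\subset\sS^{k-2}(\sS^2(U))$, by (c) there is an open set $W\Subset\sS^2(U)$ with $F\subset\sS^{k-2}(W)$. By Lemma~\ref{thin}, we may apply Theorem~\ref{merge} with $L=\overline W$ and with $\sF$ the family of thin patches. This yields finitely many thin patches with boundaries in $U$. By Lemma~\ref{small}, there is a small set $E_1\supset E$ whose interior contains these boundaries. The open set
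\[
V=\sS(U\cap\Int E_1)
\]
then contains the images of the patches. Hence $W\subset\sS(U\cup V)$, and so $F\subset\sS^{k-1}(U\cup V)$.

The induction hypothesis, applied to $U\cup V$ and $E_1$, gives a small set $E'\supset E_1$ with
\[
F\subset\sS^{k-1}\bigl((U\cup V)\cap\Int E'\bigr).
\]
Both $U\cap\Int E'$ and $V$ are contained in $\sS(U\cap\Int E')$. Therefore $F\subset\sS^k(U\cap\Int E')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W$ be an open set and $S$ a Euclidean sphere in $\CN$. Since $N\ge2$, through each point of $W\cap S$ there is a complex line that meets $S$ only at that point. A small disc about the point in this line has its boundary in $W\bs S$. Hence $W\subset\sS(W\bs S)$, and so
\begin{equation}\label{cut}
\sS^\infty(W\bs S)=\sS^\infty(W).
\end{equation}
Small discs show in the same way that removing a finite set from $W$ does not change $\sS^\infty(W)$. In particular, $U_0=U\bs F$ satisfies $F\subset\sS^\infty(U_0)$.

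Let $\nu_1,\nu_2,\dots$ be a sequence in $\{1,\dots,N\}$ that takes each value infinitely often. We construct open sets $U_n$ and compact sets $E_n$, for $n\ge1$, such that
\begin{enumerate}
\item[(A)] $F\subset\sS^\infty(U_n)$,
\item[(B)] $\overline U_n\subset U_{n-1}\cap E_n$,
\item[(C)] $E_n$ is small for the parameters $\nu=\nu_n$ and $\ep=1/n$,
\item[(D)] each component of $U_n$ has diameter at most $1/n$.
\end{enumerate}
Suppose that $U_{n-1}$ has been chosen. Since $F$ is finite, $F\subset\sS^k(U_{n-1})$ for some $k\ge1$. Lemma~\ref{shrink}, with $E=\emptyset$, gives a set $E_n$ satisfying (C) with $F\subset\sS^k(U_{n-1}\cap\Int E_n)$. By (c) there is an open set $W\Subset U_{n-1}\cap\Int E_n$ with $F\subset\sS^k(W)$. Cover $\overline W$ by finitely many open balls of diameter $1/n$, and let $U_n$ be the result of removing their boundary spheres from $W$. Then (B) is clear, and (A) follows by applying \eqref{cut} once for each sphere. Each component of $U_n$ lies in one of the balls, so (D) holds.

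Put $X=\bigcap_{n\ge1}\overline U_n$. By (B), $X$ is a compact set contained in every $U_n$. Thus $X\subset U\bs F$, and $X$ is totally disconnected by (D). From (A), (d), and (e) we get $F\subset\wh X$. Since $X\subset E_n$ for all $n$, condition (C) shows that $\beta_\nu(\wh X)=0$ for every $\nu$, so $\wh X$ contains no analytic discs. It also shows that $\cH^h_\infty(X)=\cH^{h^*}_\infty(\wh X)=0$. Because $h$ and $h^*$ are positive and increasing, this implies $\cH^h(X)=\cH^{h^*}(\wh X)=0$.

It remains to dispose of isolated points, which we do as in \cite{IL}. By \cite[Lemma~4.2]{I1}, the largest perfect subset $Y$ of a compact set $X\subset\CN$ satisfies $\wh Y\bs Y\supset\wh X\bs X$. Hence $Y$ satisfies (i), and it inherits (ii) and (iii) from $X$. Being nonempty, compact, perfect, and totally disconnected, $Y$ is a Cantor set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cantor}]
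Let $U$ be any neighborhood of the circle $T\times\{0\}$ in $\C^2$, so that the origin lies in $\sS(U)$. Apply Theorem~\ref{main} with $F=\{0\}$ and $h(t)=t/\log(e+1/t)$. The resulting Cantor set $Y$ has nontrivial hull without analytic discs. For each $s>1$ we have $t^s\le h(t)$ when $t$ is small. So (iii) shows that the Hausdorff dimensions of $Y$ and $\wh Y$ are at most $1$ and $2$, respectively. Equality holds by \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curve}]
Let $Y$ be the set of Corollary~\ref{cantor}. Like every Cantor set in $\C^2$, it is contained in an arc \cite{Wh}. We use the following theorem of Izzo \cite[Theorem~1.1]{I4}: if a compact set $Y\subset\CN$, $N\ge2$, is contained in an arc, then it is contained in an arc $J$ such that $\wh J=J\cup\wh Y$ and each component of $J\bs Y$ is a smooth open arc, and $J$ can also be taken to be a simple closed curve.

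The set $J\bs Y$ has countably many components, so $J$ has Hausdorff dimension $1$, while $\wh J=J\cup\wh Y$ has Hausdorff dimension $2$. In particular, $\wh J\ne J$. Suppose that $\sigma:\Delta\to\wh J$ is holomorphic and injective. The open set $\sigma^{-1}(\C^2\bs\wh Y)$ is mapped into $J$, which has two-dimensional measure zero, so this open set is empty. Then $\sigma(\Delta)$ is an analytic disc in $\wh Y$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} H. Alexander, \emph{Polynomial approximation and hulls in sets of finite linear measure in $\C^n$}, Amer. J. Math. \textbf{93} (1971), 65--74.

\bibitem{BS} S. Bu and W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{DL} J. Duval and N. Levenberg, \emph{Large polynomial hull with no analytic structure}, Complex Analysis and Geometry (Trento, 1995), Longman, Harlow, 1997, 119--122.

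\bibitem{Fo} O. Forster, \emph{Lectures on Riemann Surfaces}, Springer, New York, 1981.

\bibitem{I1} A. J. Izzo, \emph{Spaces with polynomial hulls that contain no analytic discs}, Math. Ann. \textbf{378} (2020), 829--852.

\bibitem{I2} A. J. Izzo, \emph{No topological condition implies equality of polynomial and rational hulls}, arXiv:1806.06160.

\bibitem{I3} A. J. Izzo, \emph{Polynomial hulls of arcs and curves}, Proc. Amer. Math. Soc. \textbf{149} (2021), 199--207.

\bibitem{I4} A. J. Izzo, \emph{Polynomial hulls of arcs and curves II}, arXiv:2106.09892.

\bibitem{IL} A. J. Izzo and N. Levenberg, \emph{A Cantor set whose polynomial hull contains no analytic discs}, Ark. Mat. \textbf{57} (2019), 373--379.

\bibitem{Jo} B. J\"oricke, \emph{A Cantor set in the unit sphere in $\C^2$ with large polynomial hull}, arXiv:math/0406169.

\bibitem{Po} E. A. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. \textbf{42} (1993), 85--144.

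\bibitem{Ro} H. L. Royden, \emph{Function theory on compact Riemann surfaces}, J. Analyse Math. \textbf{18} (1967), 295--327.

\bibitem{Ru} W. Rudin, \emph{Subalgebras of spaces of continuous functions}, Proc. Amer. Math. Soc. \textbf{7} (1956), 825--830.

\bibitem{Stol} G. Stolzenberg, \emph{A hull with no analytic structure}, J. Math. Mech. \textbf{12} (1963), 103--111.

\bibitem{Stout} E. L. Stout, \emph{Polynomial Convexity}, Birkh\"auser, Boston, 2007.

\bibitem{Vit} A. G. Vitushkin, \emph{On a problem of Rudin}, Dokl. Akad. Nauk SSSR \textbf{213} (1973), 14--15.

\bibitem{W54} J. Wermer, \emph{Algebras with two generators}, Amer. J. Math. \textbf{76} (1954), 853--859.

\bibitem{W82} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. \textbf{20} (1982), 129--135.

\bibitem{Wh} G. T. Whyburn, \emph{Concerning the proposition that every closed, compact, and totally disconnected set of points is a subset of an arc}, Fund. Math. \textbf{18} (1932), 47--60.

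\end{thebibliography}

\end{document}
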